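\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath, amsthm, amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\vol}{vol}

\title[Inequalities in primes with real coefficients]{Prime solutions of linear and nonlinear inequalities with real coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We count the prime solutions of a non-degenerate system of $m$ linear inequalities in $d\geq m+2$ variables with arbitrary real coefficients. This proves a conjecture of Walker, who treated algebraic coefficients. Our estimates are uniform in the coefficients, and we use this to count the prime points within bounded distance of a dilated smooth surface. For example, for every $k$ there are infinitely many pairs of primes $p,q$, with $q/p$ in any prescribed interval, such that $[p(q/p)^{j}]$ is prime for all $0\leq j<k$.
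\end{abstract}

\section{Statement of Results}

\subsection{Introduction}
Let $m\geq 1$ and $d\geq m+2$. A real $m\times d$ matrix $L$ is \emph{non-degenerate} if $L^{T}a$ has at least three nonzero entries for every nonzero $a\in\R^{m}$. Equivalently, $L$ has rank $m$ and the $d$ coordinate functions are pairwise linearly independent on $\ker L$. It is \emph{purely irrational} if $L^{T}a\notin\Z^{d}$ for every nonzero $a\in\R^{m}$. The problem of counting the vectors $p=(p_{1},\dots,p_{d})$ of primes for which $Lp+v$ lies in a fixed bounded set has a long history (see, for example, \cite{Ba}, \cite{GT}, \cite{Pa}, \cite{Wa}).

In this paper we solve this problem with no arithmetic restriction on the entries of $L$. Let $\PP$ be the set of primes and let $\Lambda'(n)=\one_{\PP}(n)\log n$. For $w\geq 2$, put
\[
W=\prod_{p\leq w}p,\qquad \Lambda_{w}(n)=\frac{W}{\phi(W)}\one_{(n,W)=1}.
\]

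\begin{thm}\label{main}
Let $L$ be a non-degenerate real $m\times d$ matrix, and let $F\colon\R^{d}\to\R$ and $G\colon\R^{m}\to\R$ be continuous with compact support. Let $z=z(N)$ tend to infinity with $z=o(\log N)$. Then
\[
\sum_{n\in\N^{d}}F(n/N)G(Ln+v)\Bigl(\prod_{j=1}^{d}\Lambda'(n_{j})-\prod_{j=1}^{d}\Lambda_{z}(n_{j})\Bigr)=o(N^{d-m}).
\]
The estimate is uniform for $v\in\R^{m}$, for $L$ in a compact set of non-degenerate matrices, and for $F,G$ with supports in fixed compact sets and bounded Lipschitz constants.
\end{thm}

When $L$ is purely irrational, the small primes have no effect on the count. Below, a \emph{box} is a product of bounded intervals.

\begin{thm}\label{lin}
Let $L$ be non-degenerate and purely irrational, and let $K\subset[0,\infty)^{d}$ and $B\subset\R^{m}$ be boxes. Then, uniformly for $v\in\R^{m}$,
\[
\#\{p\in\PP^{d}\cap NK\colon Lp+v\in B\}=\frac{\vol\{x\in NK\colon Lx+v\in B\}+o(N^{d-m})}{(\log N)^{d}}.
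\]
\end{thm}

For a fixed integer matrix, Theorem \ref{main} is a form of the theorem of Green, Tao and Ziegler on linear equations in primes (\cite{GT}, \cite{GTm}, \cite{GTZ}). Bienvenu \cite{Bi} extended that theorem to integer coefficients of size $(\log N)^{O(1)}$. Baker \cite{Ba} and Parsell \cite{Pa} studied one inequality in three primes by the Davenport--Heilbronn method, which for $m$ inequalities generically needs $2m+1$ variables. Walker (\cite{Wa}, Theorems 1.16 and 1.7) reached $m+2$ variables. He proved Theorems \ref{main} and \ref{lin} for a fixed matrix with algebraic entries, taking $z=\log\log\log N$, and noted that his method also covers a set of matrices of full measure. He conjectured (\cite{Wa}, Conjecture 1.21) that the estimate of Theorem \ref{main} holds for every non-degenerate $L$ if $z$ grows slowly enough in terms of $L$. Theorem \ref{main} proves this conjecture, with $z$ independent of $L$. It also gives the uniformity in $L$ left open in Remark 1.10 of \cite{Wa}.

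This uniformity allows us to replace $\ker L$ by a curved manifold, whose tangent spaces vary from point to point. For a smooth map $\Psi$, write $D\Psi$ for its Jacobian matrix and $J=\det(D\Psi\,D\Psi^{T})^{1/2}$.

\begin{thm}\label{curved}
Let $U\subset(0,\infty)^{d}$ be open, and let $\Psi\colon U\to\R^{m}$ be a smooth map such that $D\Psi(y)$ is non-degenerate for every $y\in U$. Let $\sigma$ be the surface measure on $Z=\Psi^{-1}(0)$. Suppose that for each nonzero $\zeta\in\Z^{d}$, the set of points of $Z$ at which $\zeta$ is normal to $Z$ has $\sigma$-measure zero. Then for every closed box $K\subset U$ and every box $B\subset\R^{m}$,
\[
\#\{p\in\PP^{d}\cap NK\colon N\Psi(p/N)\in B\}=\Bigl(\vol(B)\int_{Z\cap K}\frac{d\sigma}{J}+o(1)\Bigr)\frac{N^{d-m}}{(\log N)^{d}}.
\]
\end{thm}

If $\Psi$ is homogeneous of degree one, the condition on $p$ is simply $\Psi(p)\in B$. We know of no earlier result of this kind for general surfaces of arbitrary codimension. One consequence is that the primes contain long geometric progressions, up to rounding.

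\begin{cor}\label{geo}
Let $k\geq 3$ and $0<a<b$. The number of pairs of primes $(p,q)\in[N,2N]\times[aN,bN]$ such that all of
\[
p,\ q,\ [q^{2}/p],\ [q^{3}/p^{2}],\ \dots,\ [q^{k-1}/p^{k-2}]
\]
are prime is $(b-a+o(1))N^{2}/(\log N)^{k}$.
\end{cor}

\begin{rem}
The degenerate matrix $L=(1,-1,0)$ encodes the twin prime problem. The irrationality hypotheses in Theorems \ref{lin} and \ref{curved} cannot be omitted, since $|p_{1}+p_{2}-p_{3}|<1/2$ forces $p_{1}=2$ or $p_{2}=2$. Our error terms are qualitative, and the window $B$ is fixed.
\end{rem}

\subsection{Strategy and Organization}
Sun \cite{Su} controlled averages along $[n\alpha]$, weighted by the primes, by Gowers norms. His device is to restrict the fractional parts to sets on which the integer part changes by a constant, and the resulting bounds do not see the arithmetic of $\alpha$. We apply this device to $[c+a_{1}h_{1}+\dots+a_{s}h_{s}]$ with real variables $h_{l}$ (Lemma \ref{floor}). The passage from sums to real integrals is due to Walker \cite{Wb}, who obtained uniform bounds for bounded functions in this way.

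For the primes one needs a sieve majorant with the expected correlations along real linear forms. This is the only place where algebraicity is used in \cite{Wa}. We never evaluate these correlations by counting lattice points. We expand the majorant in Ramanujan sums and group the moduli into dyadic blocks. The block of size $Q$ has Gowers norm $O(Q^{-c})$, while its moments are $Q^{o(1)}$. In a product of blocks we use the Gowers norm of the block with the largest $Q$ and the moments of the others. The bounds can then be summed over all scales, for any real coefficients.

Section 2 collects the tools we quote. Section 3 contains the estimates for Ramanujan sums and the majorant. The three theorems are proved in Section 4, and Corollary \ref{geo} and two further applications in Section 5.

\section{Background}

\subsection{Notation}
We write $[x]$ for the integer part, taken coordinatewise for vectors, and $e(x)=e^{2\pi ix}$. The symbol $\E$ denotes an average, $\mathcal{C}$ is complex conjugation, and $\Z_{M}=\Z/M\Z$. The functions $\Lambda,\mu,\phi,\tau$ are those of von Mangoldt, M\"obius and Euler, and the divisor function.

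Throughout, $s=d-1\geq 2$. The letter $c$ denotes a positive constant depending only on $d$, which may change from line to line. Implied constants may depend on $d$ and on the fixed data of a statement, but never on $w$, $v$, $H$ or $N$. A term $o(1)$ tends to $0$ as $H$ or $N$ tends to infinity with $w$ fixed.

\subsection{Gowers norms and box norms}
For an interval $I$ of integers, let $\Omega(I)$ be the set of $(n,h)\in\Z\times\Z^{s}$ with $n+\omega\cdot h\in I$ for all $\omega\in\{0,1\}^{s}$. The Gowers norm of $f$ on $I$ is given by
\[
\Vert f\Vert_{U^{s}(I)}^{2^{s}}=\E_{(n,h)\in\Omega(I)}\prod_{\omega\in\{0,1\}^{s}}\mathcal{C}^{|\omega|}f(n+\omega\cdot h).
\]
It is unchanged when $f(n)$ is multiplied by $e(\gamma n)$. The set $\Omega(I)$ consists of the lattice points of a convex body of diameter $O(|I|)$ and volume $\asymp|I|^{s+1}$. Hence each residue class modulo $q$ contains a proportion $q^{-s-1}+O(1/|I|)$ of $\Omega(I)$. Any two of the forms $n+\omega\cdot h$ are linearly independent modulo every prime.

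For a bounded function $F$ on a product $X_{1}\times\dots\times X_{s}$ of probability spaces, the box norm is given by
\[
\Vert F\Vert_{\square}^{2^{s}}=\E_{h^{0},h^{1}}\prod_{\omega\in\{0,1\}^{s}}\mathcal{C}^{|\omega|}F(h^{\omega}),\qquad h^{\omega}=(h_{1}^{\omega_{1}},\dots,h_{s}^{\omega_{s}}).
\]
This is a norm (see Appendix B of \cite{GT}). If $b_{l}$ does not depend on $h_{l}$ for each $l$, the Gowers--Cauchy--Schwarz inequality and the bound $\Vert b\Vert_{\square}\leq\Vert b\Vert_{L^{2^{s}}}$ give
\begin{equation}\label{gcs}
|\E\, Fb_{1}\cdots b_{s}|\leq\Vert F\Vert_{\square}\prod_{l=1}^{s}\Vert b_{l}\Vert_{L^{2^{s}}}.
\end{equation}
We also have
\begin{equation}\label{mono}
\Vert F\one_{A_{1}\times\dots\times A_{s}}\Vert_{\square}\leq\Vert F\Vert_{\square}.
\end{equation}
Indeed, integrating first in $h_{l}^{0},h_{l}^{1}$ leaves a non-negative function of the other variables, so those variables may be restricted. Do this for two values of $l$ in turn.

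\subsection{Uniformity of the von Mangoldt function}
We use two deep results.

\begin{thm}\label{input}
For large $X$, let $\Lambda^{\sharp}=\Lambda_{z}$ with $z=\exp((\log X)^{1/10})$.

(1) (Green, Tao and Ziegler; in this form, Tao and Ter\"av\"ainen \cite{TT}) We have $\Vert\Lambda-\Lambda^{\sharp}\Vert_{U^{s}([1,X])}\to 0$ as $X\to\infty$.

(2) (Matom\"aki, Radziwi\l\l, Shao, Tao and Ter\"av\"ainen \cite{MRSTT}) Fix $\delta,\kappa>0$, and let $H$ be an integer with $X^{1/3+\delta}\leq H\leq X^{1-\delta}$. Then $\Vert\Lambda-\Lambda^{\sharp}\Vert_{U^{s}((x,x+H])}\leq\kappa$ for all but $o(X)$ integers $x\in[X,2X]$.
\end{thm}

Part (2) is needed only for Theorem \ref{curved} and Corollary \ref{geo}.

\subsection{Ramanujan sums}
For squarefree $q$, the Ramanujan sum is $c_{q}(n)=\prod_{p|q}(p\one_{p|n}-1)$. It satisfies $|c_{q}(n)|\leq(q,n)$, and
\begin{equation}\label{ram}
c_{p}^{2}=(p-1)+(p-2)c_{p},\qquad \Lambda_{w}=\prod_{p\leq w}\Bigl(1-\frac{c_{p}}{p-1}\Bigr)=\sum_{q|W}\frac{\mu(q)}{\phi(q)}c_{q}.
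\end{equation}

\section{Estimation of Ramanujan Expansions}

Fix $r=d4^{s}$ and a constant $\eta>0$ that is sufficiently small in terms of $d$.

\begin{defn}
A \emph{$(w,H)$-tail} is a function
\[
\theta=\sum_{w<q\leq H^{\eta}}a_{q}c_{q},
\]
where $q$ runs over squarefree integers and the $a_{q}$ are real with $|a_{q}|\leq\tau(q)^{2}/\phi(q)$. For $Q\in\{w,2w,4w,\dots\}$, the \emph{block} $\theta_{Q}$ is the part of the sum with $Q<q\leq 2Q$.
\end{defn}

Estimates similar to the next lemma appear in \cite{KMTT}.

\begin{lem}\label{block}
Let $\theta$ be a $(w,H)$-tail and let $I$ be an interval of at least $H$ integers. Then for every $\delta>0$,
\[
\Vert\theta_{Q}\Vert_{U^{s}(I)}\ll Q^{-1/2^{s+1}},\qquad \bigl(\E_{n\in I}|\theta_{Q}(n)|^{r}\bigr)^{1/r}\ll_{\delta}Q^{\delta}.
\]
In particular, $\Vert\theta\Vert_{U^{s}(I)}\ll w^{-c}$.
\end{lem}

\begin{proof}
We may assume $Q\leq H^{\eta}$. The divisor bound gives $a_{q}\ll_{\delta}q^{-1+\delta}$, so
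\[
|\theta_{Q}(n)|\ll_{\delta}Q^{-1+\delta}\sum_{q\leq 2Q}(q,n)\ll Q^{\delta}\,\#\{t\leq 2Q\colon t|n\}.
\]
Since $(2Q)^{r}\ll H$, the $r$-th moment on $I$ of the last cardinality is
\[
\ll\sum_{t_{1},\dots,t_{r}\leq 2Q}\frac{1}{\operatorname{lcm}(t_{1},\dots,t_{r})}\leq\sum_{\ell\leq(2Q)^{r}}\frac{\tau(\ell)^{r}}{\ell}\ll_{\delta}Q^{\delta}.
\]
As $\delta$ is arbitrary, the moment bound follows.

Now expand $\Vert\theta_{Q}\Vert_{U^{s}(I)}^{2^{s}}$ as a sum over tuples $(q_{\omega})_{\omega\in\{0,1\}^{s}}$. Let $\ell$ be the least common multiple of a tuple, so that $Q<\ell\leq(2Q)^{2^{s}}$. We replace the average of $\prod_{\omega}c_{q_{\omega}}(n+\omega\cdot h)$ over $\Omega(I)$ by its average over $\Z_{\ell}^{s+1}$. The total error is $O(Q^{O(1)}/H)=O(1/Q)$, because $\eta$ is small.

The average over $\Z_{\ell}^{s+1}$ is a product over the primes $p|\ell$. Suppose that $p$ divides exactly $k$ of the $q_{\omega}$. If $k=1$, the factor at $p$ vanishes. If $k\geq 2$, we bound $k-2$ of the functions $c_{p}$ by $p$. The other two are independent and have mean absolute value at most $2$, so the factor at $p$ is at most $4p^{k-2}$ in absolute value. The whole average is therefore at most $\tau(\ell)^{2}\ell^{-2}\prod_{\omega}q_{\omega}$ in absolute value. Hence
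\[
\Vert\theta_{Q}\Vert_{U^{s}(I)}^{2^{s}}\ll Q^{1/4}\sum_{\ell>Q}\frac{\tau(\ell)^{2^{s}+2}}{\ell^{2}}+\frac{1}{Q}\ll Q^{-1/2}.
\]
The last assertion follows by summing over $Q$.
\end{proof}

Our majorant is Selberg's, in the form of the enveloping sieve of \cite{RR} and \cite{GTr}. Put $R=H^{\eta/2}$ and
\[
\nu=\frac{1}{V}\Bigl(\sum_{q\leq R}\frac{\mu(q)}{\phi(q)}c_{q}\Bigr)^{2},\qquad V=\sum_{q\leq R}\frac{\mu^{2}(q)}{\phi(q)}\geq\log R.
\]
Then $\nu\geq 0$, and $\nu(p)=V$ for every prime $p>R$.

\begin{lem}\label{selberg}
Fix $w\geq 2$. For large $H$ there is a $(w,H)$-tail $\theta$ such that $\nu=\Lambda_{w}+\theta+o(1)$ uniformly on $\Z$.
\end{lem}

\begin{proof}
Expand the square and use the first identity in (\ref{ram}) at the primes common to the two moduli. This gives $\nu=\sum_{q\leq R^{2}}b_{q}c_{q}$, where $q$ is squarefree and
\[
b_{q}=\sum_{q_{1}q_{2}t=q}\frac{\mu(q_{1}q_{2})}{\phi(q_{1}q_{2})}\cdot\frac{\prod_{p|t}(p-2)}{\phi(t)^{2}}\cdot\frac{1}{V}\sum_{\substack{h\leq R/(t\max(q_{1},q_{2}))\\(h,q)=1}}\frac{\mu^{2}(h)}{\phi(h)}.
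\]
The last factor, including $1/V$, lies in $[0,1]$. Hence $|b_{q}|\leq\prod_{p|q}3/(p-1)$. For fixed $q$ that factor tends to $\phi(q)/q$, by the standard estimate $\sum_{h\leq y,(h,q)=1}\mu^{2}(h)/\phi(h)\sim(\phi(q)/q)\log y$. So
\[
b_{q}\longrightarrow\frac{\phi(q)}{q}\prod_{p|q}\Bigl(-\frac{2}{p-1}+\frac{p-2}{(p-1)^{2}}\Bigr)=\frac{\mu(q)}{\phi(q)}.
\]
By (\ref{ram}), the terms with $q\leq w$ in the expansion of $\nu-\Lambda_{w}$ contribute $o(1)$. The remaining terms form a $(w,H)$-tail once $W\leq H^{\eta}$.
\end{proof}

Finally, we restate Theorem \ref{input} with a fixed parameter $w$. What matters is that the bound is a power of $w$. The comparison of two sieve levels follows \cite{TT}.

\begin{prop}\label{unif}
There is a constant $C$, depending only on $d$, such that the following hold for each fixed $w\geq 2$.

(1) $\Vert\Lambda-\Lambda_{w}\Vert_{U^{s}([1,H])}\leq Cw^{-1/2^{s}}$ for all large $H$.

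(2) If $0<a<b$ are fixed and $H=[N^{2/5}]$, then $\Vert\Lambda-\Lambda_{w}\Vert_{U^{s}((x,x+H])}\leq Cw^{-1/2^{s}}$ for all but $o(N)$ integers $x\in[aN,bN]$.
\end{prop}

\begin{proof}
By Theorem \ref{input} and a dyadic decomposition of $[aN,bN]$, it is enough to prove
\[
\Vert\Lambda_{z}-\Lambda_{w}\Vert_{U^{s}(I)}^{2^{s}}\ll w^{-1}+o(1)
\]
uniformly for intervals $I$ of $H$ integers and $w\leq z\leq\exp(\sqrt{\log H})$. The left side is $\sum_{S}(-1)^{|S|}A_{S}$, where $S$ runs over the subsets of $\{0,1\}^{s}$ and
\[
A_{S}=\E_{(n,h)\in\Omega(I)}\prod_{\omega\in S}\Lambda_{z}(n+\omega\cdot h)\prod_{\omega\notin S}\Lambda_{w}(n+\omega\cdot h).
\]
This is a sieve problem of bounded dimension. At each prime $p\leq z$ we remove a proportion at most $2^{s}/p$ of the classes in $\Z_{p}^{s+1}$, and we never remove the class $n=1$, $h=0$. The remainder for a modulus $q$ has relative size $O(q^{s+1}/H)$. The fundamental lemma of the sieve (\cite{IK}, Lemma 6.3), with level $H^{\eta}$, gives
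\[
A_{S}=(1+o(1))\prod_{p\leq z}\beta_{p}(S)+o(1),
\]
where $\beta_{p}(S)$ is the mean over $\Z_{p}^{s+1}$ of the factor at $p$. Pairwise independence of the forms gives $\beta_{p}(S)=1+O(p^{-2})$. For $p\leq w$, the value $\beta_{p}(S)$ does not depend on $S$. Thus all the $A_{S}$ agree up to $O(1/w)+o(1)$, and the alternating sum has this size.
\end{proof}

\section{Inequalities in Primes}

\subsection{Comparison with the Local Model}
In this subsection $\mathcal{K}$ is a compact set of non-degenerate matrices, $G$ is smooth with compact support, $L\in\mathcal{K}$, $v\in\R^{m}$, and $I_{1},\dots,I_{d}$ are intervals of $H$ integers.

Deleting a column of $L$ leaves a matrix of rank $m$, one of whose $m\times m$ minors is bounded away from $0$ uniformly on $\mathcal{K}$. Solving for the corresponding variables, we see that for each $j$ and $t$,
\begin{equation}\label{count}
\#\{n\in I_{1}\times\dots\times I_{d}\colon n_{j}=t,\ |Ln+v|\ll 1\}\ll H^{d-m-1}.
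\end{equation}

The next lemma removes the integer parts, by the device of \cite{Su}.

\begin{lem}\label{floor}
Let $C\geq 1$, $c_{0}\in\R$ and $C^{-1}\leq|a_{1}|,\dots,|a_{s}|\leq C$. Let $f$ be supported on an interval $I$ of at most $CH$ integers. Then the function
\[
F(h)=f([c_{0}+a_{1}h_{1}+\dots+a_{s}h_{s}]),\qquad h\in[0,H]^{s},
\]
satisfies $\Vert F\Vert_{\square}\ll_{C}\Vert f\Vert_{U^{s}(I)}$.
\end{lem}

\begin{proof}
Put $y_{l}=a_{l}h_{l}$ and $Y=[CH]+1$. By (\ref{mono}), it suffices to bound the box norm of $f([c_{0}+\sum y_{l}])$ on $[-Y,Y)^{s}$. Write $y_{l}=n_{l}+t_{l}$ with $n_{l}\in\Z$ and $t_{l}\in[0,1)$. The quantity $b=[c_{0}+\sum t_{l}]$ takes at most $s+1$ values. If $A_{b}\subset[0,1)^{s}$ is the set on which it equals $b$, then
\[
f\Bigl(\Bigl[c_{0}+\sum_{l}y_{l}\Bigr]\Bigr)=\sum_{b}f\Bigl(b+\sum_{l}n_{l}\Bigr)\one_{A_{b}}(t).
\]
The box norm of each summand is the product of the box norms of its two factors, and the second of these is at most $1$.

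The values $b+\sum n_{l}$ fill an interval $I'$ of length $O(H)$, and we may assume that it meets $I$. Choose $M\asymp H$ larger than $2Y$ and than $2|I\cup I'|$, and regard $f$ as a function on $\Z_{M}$. By (\ref{mono}), the box norm of the first factor is at most a constant times the box norm of $f(b+\sum n_{l})$ on $\Z_{M}^{s}$. The $2^{s}$-th power of the latter is
\[
\E_{n\in\Z_{M},\,h\in\Z_{M}^{s}}\prod_{\omega}\mathcal{C}^{|\omega|}f(n+\omega\cdot h)=\frac{|\Omega(I)|}{M^{s+1}}\Vert f\Vert_{U^{s}(I)}^{2^{s}}\ll\Vert f\Vert_{U^{s}(I)}^{2^{s}}.\qedhere
\]
\end{proof}

\begin{prop}\label{gvn}
Let $\theta$ be a $(w,H)$-tail such that $\rho=1+\theta$ is non-negative on $\Z$. Let $f_{j}\colon I_{j}\to\mathbb{C}$ satisfy $|f_{j}|\leq\rho$ for $1\leq j\leq d$. Then
\[
\Bigl|H^{m-d}\sum_{n\in I_{1}\times\dots\times I_{d}}G(Ln+v)\prod_{j=1}^{d}f_{j}(n_{j})\Bigr|\ll_{\mathcal{K},G}\min_{j}\Vert f_{j}\Vert_{U^{s}(I_{j})}+w^{-c}.
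\]
\end{prop}

\begin{proof}
Extend $f_{j}$ by zero. By symmetry, it is enough to prove the bound with $\Vert f_{d}\Vert_{U^{s}(I_{d})}$ in place of the minimum.

Choose a cube $B$, depending only on $\mathcal{K}$ and $G$, such that $Lx+v\in B$ whenever $G(L[x]+v)\neq 0$. The sum in the statement equals
\[
\int_{\R^{d}}\one_{B}(Lx+v)\,G(L[x]+v)\prod_{j}f_{j}([x_{j}])\,dx.
\]
Substitute $G(u)=\int\widehat{G}(\xi)e(\xi\cdot u)\,d\xi$. For fixed $\xi$, this replaces $G$ by a constant and multiplies each $f_{j}$ by a linear phase, which changes neither $|f_{j}|$ nor its Gowers norm. Since $\widehat{G}$ is integrable, we may drop the factor $G$.

Next, split $\R^{d}$ into $\ker L$ and its orthogonal complement. The condition $Lx+v\in B$ confines the second component to a set of bounded measure. So it suffices to bound, uniformly in $x\in\R^{d}$,
\begin{equation}\label{fibre}
H^{m-d}\int_{\ker L}\prod_{j}f_{j}([x_{j}+y_{j}])\,dy.
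\end{equation}

For each $l$, no coordinate other than the $l$-th vanishes identically on $\ker L\cap\{y_{l}=0\}$. A generic vector $u_{l}=(a_{1l},\dots,a_{dl})$ of this space therefore has $a_{ll}=0$ and $a_{jl}\neq 0$ for $j\neq l$. The space depends continuously on $L$. By compactness, we can arrange that $C^{-1}\leq|a_{jl}|\leq C$ for $j\neq l$, with $C$ depending only on $\mathcal{K}$.

In (\ref{fibre}), replace $y$ by $y+\sum_{l}h_{l}u_{l}$ and average over $h\in[0,H]^{d}$. The new integrand vanishes unless $y$ lies in a set of measure $O(H^{d-m})$. Fix $y$ and put
\[
\ell_{j}(h)=x_{j}+y_{j}+\sum_{l\neq j}a_{jl}h_{l},\qquad F_{j}=f_{j}([\ell_{j}]),\qquad\rho_{j}=\rho([\ell_{j}]).
\]
Then $|F_{j}|\leq\rho_{j}$, and neither function depends on $h_{j}$. By Lemma \ref{floor}, it remains to prove
\begin{equation}\label{goal}
|\E_{h}F_{1}\cdots F_{d}|\ll\Vert F_{d}\Vert_{\square}+w^{-c},
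\end{equation}
where the box norm is taken in $h_{1},\dots,h_{s}$.

\textbf{Claim.} Let $E$ be any set of pairs $(j,\omega)$ with $1\leq j\leq d$ and $\omega\in\{0,1\}^{\{1,\dots,d\}\setminus\{j\}}$. Then
\[
\E_{h^{0},h^{1}\in[0,H]^{d}}\prod_{(j,\omega)\in E}\rho_{j}(h^{\omega})=1+O(w^{-c}).
\]

To prove the Claim, write $\rho=1+\sum_{Q}\theta_{Q}$ and multiply out. Apart from the term $1$, we get averages of non-empty products of at most $d2^{s}$ functions $\theta_{Q'}([\ell_{j}(h^{\omega})])$, attached to distinct pairs $(j,\omega)$. In one such product, choose a factor with the largest block size $Q$, and let $(j,\omega)$ be its pair. It depends on the $s$ variables $h_{l}^{\omega_{l}}$, $l\neq j$.

Every other factor, with pair $(j',\omega')$, omits one of these variables. If $j'\neq j$, it omits the one with $l=j'$. If $j'=j$, it omits one with $\omega_{l}\neq\omega'_{l}$. We may therefore group the other factors into $s$ functions $b_{l}$, with $b_{l}$ independent of $h_{l}^{\omega_{l}}$.

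Apply (\ref{gcs}) in these $s$ variables, and then H\"older's inequality in the remaining ones. The average is bounded by the box norm of the chosen factor times the product of the $L^{r}$ norms of the others. Each $[\ell_{j}]$ takes values in an interval of $O(H)$ integers, which we may take to contain at least $H$ integers, and takes each value with probability $O(1/H)$. So Lemmas \ref{floor} and \ref{block} bound the box norm by $O(Q^{-1/2^{s+1}})$, and Lemma \ref{block} bounds each $L^{r}$ norm by $O_{\delta}(Q^{\delta})$. For small $\delta$, the average is $O(Q^{-c})$.

There are $O((i+1)^{d2^{s}})$ products whose largest block size is $Q=2^{i}w$. Summing over $i\geq 0$ proves the Claim.

We deduce (\ref{goal}) by the weighted Cauchy--Schwarz argument of \cite{GT} and \cite{CFZ}. For $0\leq k\leq s$, double the variables $h_{1},\dots,h_{k}$, keep one copy of the others, and set
\[
A_{k}=\E\prod_{j>k}\ \prod_{\omega\in\{0,1\}^{k}}\mathcal{C}^{|\omega|}F_{j}(h^{\omega})\ \prod_{j\leq k}\ \prod_{\omega\in\{0,1\}^{\{1,\dots,k\}\setminus\{j\}}}\rho_{j}(h^{\omega}).
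\]
Thus $A_{0}$ is the average in (\ref{goal}). In $A_{k-1}$, the factors with $j=k$ do not depend on $h_{k}$, and their product is bounded by $P=\prod_{\omega\in\{0,1\}^{k-1}}\rho_{k}(h^{\omega})$. Let $\Phi$ be the product of the other factors. By the Cauchy--Schwarz inequality and the Claim,
\[
|A_{k-1}|^{2}\leq\E P\cdot\E\bigl(P\,|\E_{h_{k}}\Phi|^{2}\bigr)=\E P\cdot A_{k}\ll A_{k}.
\]
Hence $|A_{0}|^{2^{s}}\ll A_{s}$.

Write $A_{s}=\E\,\Delta Y$, where $\Delta=\prod_{\omega\in\{0,1\}^{s}}\mathcal{C}^{|\omega|}F_{d}(h^{\omega})$ and $Y$ is the average over $h_{d}$ of the product of the factors $\rho_{j}$ in $A_{s}$. Put $D=\prod_{\omega\in\{0,1\}^{s}}\rho_{d}(h^{\omega})$, so that $|\Delta|\leq D$. The Claim gives $\E\,DY^{i}=1+O(w^{-c})$ for $i=0,1,2$; for $i=2$ we double $h_{d}$. Therefore
\[
|\E\,\Delta(Y-1)|^{2}\leq\E D\cdot\E\,D(Y-1)^{2}\ll w^{-c}.
\]
Since $\E\Delta=\Vert F_{d}\Vert_{\square}^{2^{s}}$, this proves (\ref{goal}).
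\end{proof}

For $\gamma\in\R^{d}$, write
\[
S(f)=H^{m-d}\sum_{n\in I_{1}\times\dots\times I_{d}}G(Ln+v)\,e(\gamma\cdot n)\prod_{j=1}^{d}f(n_{j}).
\]

\begin{prop}\label{local}
Fix $w\geq 2$. Let $H$ be large and $I_{1},\dots,I_{d}\subset[1,H^{3}]$. The following hold uniformly in $L\in\mathcal{K}$, $v$, $\gamma$ and the intervals.

(1) $|S(\Lambda')|+|S(\Lambda_{w})|\ll(\log w)^{d}$.

(2) $|S(\Lambda')-S(\Lambda_{w})|\ll(\log w)^{d}\bigl(\max_{j}\Vert\Lambda-\Lambda_{w}\Vert_{U^{s}(I_{j})}+w^{-c}\bigr)$.

(3) If $z\geq w$ and $\prod_{p\leq z}p\leq H^{\eta}$, then $|S(\Lambda_{z})-S(\Lambda_{w})|\ll(\log w)^{d}w^{-c}$.
\end{prop}

\begin{proof}
Let $f(n)=\Lambda'(n)\one_{n>R}$. By (\ref{count}), $S(\Lambda')=S(f)+o(1)$. The function $\Lambda-f$ is $O(\log H)$ on $I_{j}$ and is nonzero at $O(H^{1/2}\log H)$ points of $I_{j}$. So $\Vert\Lambda-f\Vert_{U^{s}(I_{j})}=o(1)$. As $H$ is large in terms of $w$, it suffices to prove (1) and (2) with $f$ in place of both $\Lambda'$ and $\Lambda$.

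Put $M=W/\phi(W)$, so that $1\leq M\ll\log w$ and $0\leq\Lambda_{w}\leq M$. Take $\theta$ from Lemma \ref{selberg} and let $\rho=1+\theta/(3M)$. The function $\theta/(3M)$ is again a $(w,H)$-tail, and
\[
3M\rho=3M+\nu-\Lambda_{w}+o(1)\geq M+\nu>0.
\]
On $[1,H^{3}]$ we have $f\ll\nu$, since $V\gg\log H$. Hence $f$, $\Lambda_{w}$ and $|f-\Lambda_{w}|$ are all $O(M\rho)$ there.

By Lemma \ref{block}, a function bounded by $\rho$ has Gowers norm at most $\Vert\rho\Vert_{U^{s}(I_{j})}\ll 1$. Divide each function by a constant multiple of $M$ and absorb the phases $e(\gamma_{j}n_{j})$. Proposition \ref{gvn} then gives (1). For (2), apply it in the same way to each term of
\[
\prod_{j}f(n_{j})-\prod_{j}\Lambda_{w}(n_{j})=\sum_{j}\Bigl(\prod_{i<j}f(n_{i})\Bigr)(f-\Lambda_{w})(n_{j})\Bigl(\prod_{i>j}\Lambda_{w}(n_{i})\Bigr).
\]

For (3), note from (\ref{ram}) that $\theta=\Lambda_{z}-\Lambda_{w}$ is a $(w,H)$-tail. Repeat the argument with both $f$ and $\nu$ equal to $\Lambda_{z}$. Lemma \ref{block} gives $\Vert f-\Lambda_{w}\Vert_{U^{s}(I_{j})}\ll w^{-c}$.
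\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{lin}}
In this subsection, let
\[
T_{N}(f)=N^{m-d}\sum_{n\in\N^{d}}F(n/N)G(Ln+v)\prod_{j=1}^{d}f(n_{j}).
\]

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that $F$ and $G$ are smooth, with $F$ supported in $[-C,C]^{d}$. Take $H=[CN]$ and $I_{j}=\{1,\dots,H\}$. Fourier inversion for $F$ writes $T_{N}(f)$ as an integral of sums $S(f)$ over $\gamma$, against a measure of bounded total variation. Since $z=o(\log N)$, the hypotheses of Proposition \ref{local}(3) hold for large $N$. By Propositions \ref{local} and \ref{unif}(1), for each fixed $w$,
\begin{equation}\label{compare}
\limsup_{N\to\infty}\ \sup_{L\in\mathcal{K},\,v}|T_{N}(f)-T_{N}(\Lambda_{w})|\ll w^{-c}\qquad(f=\Lambda'\text{ or }f=\Lambda_{z}).
\end{equation}
Here we have absorbed $(\log w)^{d}$ by reducing $c$. Subtracting the two cases and letting $w\to\infty$ proves the theorem for smooth $F,G$.

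Taking $w=2$ in (\ref{compare}) and using (\ref{count}), we also get $T_{N}(\Lambda'),T_{N}(\Lambda_{z})=O(1)$ for smooth $F,G$. Apply this to non-negative smooth functions equal to $1$ on large balls. It follows that changing $F$ and $G$ by at most $\delta$, within fixed compact sets, changes both sums by $O(\delta)$. So continuous $F,G$ may be replaced by smooth approximations. For a family with bounded supports and bounded Lipschitz constants, finitely many approximations suffice for each $\delta$, by the Arzel\`a--Ascoli theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lin}]
Let $F,G$ be smooth with compact support, and put $\varphi_{N}(x)=F(x/N)G(Lx+v)$. Fix $w$. The function $\prod_{j}\Lambda_{w}(n_{j})$ is periodic modulo $W$ and has mean $1$. Poisson summation gives
\begin{equation}\label{poisson}
N^{m-d}\sum_{n\in\Z^{d}}\varphi_{N}(n)\prod_{j}\Lambda_{w}(n_{j})=\sum_{\zeta\in W^{-1}\Z^{d}}\lambda_{\zeta}\,N^{m-d}\int\varphi_{N}(x)e(\zeta\cdot x)\,dx,
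\end{equation}
where $\lambda_{0}=1$ and $|\lambda_{\zeta}|\leq 1$. The derivatives of $\varphi_{N}$ of each order are bounded, and its support has volume $O(N^{d-m})$. So the terms on the right are $O((1+|\zeta|)^{-d-1})$, uniformly in $N$ and $v$.

If $\zeta\neq 0$, then $\zeta$ is not in the row space of $L$, because $L$ is purely irrational. Choose $u\in\ker L$ with $\zeta\cdot u=1$. Integrating by parts in the direction $u$ shows that the term for $\zeta$ is $O_{\zeta}(1/N)$. Hence (\ref{poisson}) equals $N^{m-d}\int\varphi_{N}+o(1)$, uniformly in $v$.

Now choose non-negative smooth functions $F^{-}\leq\one_{K}\leq F^{+}$ and $G^{-}\leq\one_{B}\leq G^{+}$, with $F^{-}$ supported in $(0,\infty)^{d}$, which differ from the indicators only within distance $\delta$ of the boundaries and are at most $1$. Solving for $m$ variables as in (\ref{count}), we see that the two resulting values of $N^{m-d}\int\varphi_{N}$ differ by $O(\delta)$. Apply (\ref{compare}) to both pairs. Use that, for $(F^{+},G^{+})$, the sum over $\N^{d}$ is at most the sum over $\Z^{d}$. Letting $N\to\infty$, then $w\to\infty$, and then $\delta\to 0$, we obtain
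\[
\sum_{\substack{n\in\N^{d}\cap NK\\ Ln+v\in B}}\prod_{j}\Lambda'(n_{j})=\vol\{x\in NK\colon Lx+v\in B\}+o(N^{d-m}).
\]
By (\ref{count}), the vectors with some $n_{j}\leq N/(\log N)^{d+1}$ contribute $o(N^{d-m})$ to this sum and $o(N^{d-m}/(\log N)^{d})$ to the unweighted count. For all other prime vectors, the weight is $(1+o(1))(\log N)^{d}$.
\end{proof}

\subsection{Proof of Theorem \ref{curved}}
Let $F$ and $G$ be smooth, with compact supports in $U$ and $\R^{m}$. We now put
\[
\varphi_{N}(x)=F(x/N)G(N\Psi(x/N)),\qquad T_{N}(f)=N^{m-d}\sum_{n\in\Z^{d}}\varphi_{N}(n)\prod_{j=1}^{d}f(n_{j}).
\]

\begin{prop}\label{curvedcompare}
For each fixed $w\geq 2$, we have $\limsup_{N}|T_{N}(\Lambda')-T_{N}(\Lambda_{w})|\ll w^{-c}$.
\end{prop}

\begin{proof}
Let $K'\subset U$ be a compact neighbourhood of the support of $F$, and let $\mathcal{K}=D\Psi(K')$. Put $H=[N^{2/5}]$, and for $x\in\Z^{d}$ let $I_{x}=\prod_{j}(x_{j},x_{j}+H]$. Every $n\in\Z^{d}$ lies in exactly $H^{d}$ of these cubes. Let $\mathcal{X}$ be the set of $x$ such that $\varphi_{N}(n)\neq 0$ for some integer point $n\in I_{x}$. For large $N$, every $x\in\mathcal{X}$ satisfies $x/N\in K'$ and $|N\Psi(x/N)|\ll H$.

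For each $j$ and $t$,
\begin{equation}\label{slice}
\#\{x\in\mathcal{X}\colon x_{j}=t\}\ll N^{d-m-1}H^{m}.
\end{equation}
Indeed, by non-degeneracy and the inverse function theorem, $K'$ is covered by finitely many balls with the following property. For some set $S$ of $m$ indices with $j\notin S$, the map $y\mapsto(\Psi(y),(y_{i})_{i\notin S})$ is bi-Lipschitz on the ball. Within one ball, fixing the coordinates outside $S$ confines $x\in\mathcal{X}$ to a set of diameter $O(H)$. This proves (\ref{slice}), and hence $|\mathcal{X}|\ll N^{d-m}H^{m}$.

For $x\in\mathcal{X}$, put $L_{x}=D\Psi(x/N)$ and $v_{x}=N\Psi(x/N)-L_{x}x$. Taylor's theorem gives $N\Psi(n/N)=L_{x}n+v_{x}+O(H^{2}/N)$ on $I_{x}$. Thus
\[
\varphi_{N}(n)=F(x/N)G(L_{x}n+v_{x})+O(N^{-1/5}).
\]
The error vanishes unless $|L_{x}n+v_{x}|\ll 1$, which by (\ref{count}) holds for $O(H^{d-m})$ points of $I_{x}$. For $f=\Lambda'$ or $\Lambda_{w}$ we have $f\ll\log N$ on the relevant range, so
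\[
T_{N}(f)=\frac{1}{N^{d-m}H^{m}}\sum_{x\in\mathcal{X}}F(x/N)S_{x}(f)+o(1).
\]
Here $S_{x}$ is the sum $S$ formed with $L_{x}$, $v_{x}$, the cube $I_{x}$ and $\gamma=0$.

Call $x$ \emph{good} if the bound of Proposition \ref{unif}(2) holds on all $d$ sides of $I_{x}$. For good $x$, Proposition \ref{local}(2) gives $|S_{x}(\Lambda')-S_{x}(\Lambda_{w})|\ll w^{-c}$. By Proposition \ref{unif}(2) and (\ref{slice}), only $o(N^{d-m}H^{m})$ points of $\mathcal{X}$ are not good. By Proposition \ref{local}(1), these contribute $o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{curved}]
The derivatives of $\varphi_{N}$ of each order are again bounded. Its support has volume $O(N^{d-m})$, by the coarea formula. So (\ref{poisson}) holds, with terms that are $O((1+|\zeta|)^{-d-1})$. Apart from the factor $\lambda_{\zeta}$, the term for $\zeta$ is
\[
N^{m}\int F(y)G(N\Psi(y))e(N\zeta\cdot y)\,dy.
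\]
For any continuous $F_{0}$ and $G_{0}$ with compact supports in $U$ and $\R^{m}$, the coarea formula gives
\begin{equation}\label{coarea}
N^{m}\int F_{0}(y)G_{0}(N\Psi(y))\,dy\longrightarrow\int G_{0}\cdot\int_{Z}F_{0}\,\frac{d\sigma}{J}.
\end{equation}
This evaluates the term $\zeta=0$.

Let $\zeta\neq 0$ and $\delta>0$. The set $E$ of points $y$ in the support of $F$ with $\zeta\perp\ker D\Psi(y)$ is compact, and $\sigma(E\cap Z)=0$ by hypothesis. Choose a smooth $\chi$ with values in $[0,1]$, equal to $1$ near $E$, such that $\int_{Z}\chi|F|\,d\sigma/J<\delta$. By (\ref{coarea}), $\chi F$ contributes $O(\delta)$ for large $N$.

Near the support of $(1-\chi)F$, the orthogonal projection of $\zeta$ onto $\ker D\Psi(y)$ is nonzero. Normalizing it gives a smooth vector field $u$ with $D\Psi\,u=0$ and $\zeta\cdot u=1$. The derivative of $G(N\Psi)$ along $u$ vanishes. Integrating by parts along $u$ shows that $(1-\chi)F$ contributes $O_{\zeta,\delta}(1/N)$.

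Every term with $\zeta\neq 0$ therefore tends to $0$, and the limit of $T_{N}(\Lambda_{w})$ does not depend on $w$. By Proposition \ref{curvedcompare},
\[
T_{N}(\Lambda')\longrightarrow\int G\cdot\int_{Z}F\,\frac{d\sigma}{J}.
\]
Each coordinate function is a submersion on $Z$, so $\sigma(Z\cap\partial K)=0$. We can thus pass to $\one_{K}$ and $\one_{B}$ by approximating from above and below. Finally, $\log p_{j}=(1+o(1))\log N$ on $NK$, since $K$ is a compact subset of $(0,\infty)^{d}$.
\end{proof}

\section{Other Applications}

\subsection{Geometric Progressions}
\begin{proof}[Proof of Corollary \ref{geo}]
On $U=(0,\infty)^{k}$, with coordinates $y_{0},\dots,y_{k-1}$, let
\[
\Psi(y)=(y_{0}^{1-j}y_{1}^{j}-y_{j})_{2\leq j<k}.
\]
This map is homogeneous of degree one, and $D\Psi$ has rank $m=k-2$. On $\ker D\Psi(y)$, the $j$-th coordinate is a positive multiple of
\[
(1-j)\frac{dy_{0}}{y_{0}}+j\frac{dy_{1}}{y_{1}},\qquad 0\leq j<k.
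\]
These forms are pairwise independent, so $D\Psi(y)$ is non-degenerate.

The kernel contains $(1,t,\dots,t^{k-1})$, where $t=y_{1}/y_{0}$. A nonzero integer vector is orthogonal to this vector for only finitely many $t$, so the last hypothesis of Theorem \ref{curved} holds. Take $B=[0,1)^{k-2}$ and $K=[1,2]\times[a,b]\times[C^{-1},C]^{k-2}$ with $C$ large. The surface $Z$ is a graph over $(y_{0},y_{1})$, on which $d\sigma/J=dy_{0}\,dy_{1}$. The constant in Theorem \ref{curved} is therefore $b-a$.
\end{proof}

\subsection{Integer Parts of Linear Forms}
The following extends the count in Corollary 1.13 of \cite{Wa} to transcendental coefficients, such as $\theta_{j}=\pi^{j}$.

\begin{thm}
Let $\theta_{1},\dots,\theta_{k}>0$ be such that $1,\theta_{1},\dots,\theta_{k}$ are linearly independent over $\mathbb{Q}$. The number of pairs of primes $p,q\leq N$ for which $[p+\theta_{j}q]$ is prime for all $1\leq j\leq k$ is $(1+o(1))N^{2}/(\log N)^{k+2}$.
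\end{thm}

\begin{proof}
Let $Lx=(x_{1}+\theta_{j}x_{2}-x_{j+2})_{1\leq j\leq k}$. The forms $x_{1}$, $x_{2}$ and $x_{1}+\theta_{j}x_{2}$ are pairwise independent, so $L$ is non-degenerate. If $L^{T}a$ is an integer vector, then $a\in\Z^{k}$ and $\sum a_{j}\theta_{j}\in\Z$, so $a=0$. Apply Theorem \ref{lin} with $v=0$, $B=[0,1)^{k}$ and $K=[0,1]^{2}\times[0,C]^{k}$ for large $C$.
\end{proof}

\subsection{Patterns along Shifted Primes}
Sun \cite{Su} found the following pattern in every set of positive upper Banach density. We find it in the primes, using a matrix that for $k\geq 2$ is not purely irrational.

\begin{thm}
Let $\alpha>0$ be irrational and $k\geq 1$. For large $N$, there are $\gg_{\alpha,k}N^{2}/(\log N)^{k+2}$ pairs of primes $p,q\leq N$ such that, with $n=p-1$, all of
\[
q,\ q+[n\alpha],\ \dots,\ q+[kn\alpha]
\]
are prime.
\end{thm}

\begin{proof}
Use the variables $(t,x_{0},\dots,x_{k})$. Let $L$ and $v$ be given by the $k$ affine forms
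\[
\alpha(t-1)-x_{1}+x_{0},\qquad x_{j}-2x_{j+1}+x_{j+2}\quad(0\leq j\leq k-2).
\]
On $\ker L$, the coordinates are $t$ and $x_{0}+j\alpha t$, so $L$ is non-degenerate. Take $G(u)=g(u_{1})\prod_{i\geq 2}g_{0}(u_{i})$, where $g,g_{0}\geq 0$ are smooth, $g\not\equiv 0$ is supported in $(0,1/k)$, and $g_{0}$ is supported in $(-1,1)$ with $g_{0}(0)=1$. An integer point at which the factor $G$ is nonzero satisfies
\[
x_{j}=x_{0}+j[(t-1)\alpha]=x_{0}+[j(t-1)\alpha].
\]
Let $F\geq 0$ be smooth, supported in $(0,1)^{2}\times(0,\infty)^{k}$, and positive at some point of $\ker L$.

Fix $w$. By Weyl's theorem, the pairs $(t,(t-1)\alpha)$ with $t\in\N$ are equidistributed in $\Z_{W}\times\R/W\Z$. Hence, in the notation of Section 4.2,
\[
T_{N}(\Lambda_{w})\longrightarrow A\cdot\E_{x,h\in\Z_{W}}\prod_{j=0}^{k}\Lambda_{w}(x+jh),
\]
where $A>0$ does not depend on $w$. The last average is a product over the primes $\ell\leq w$ of positive factors of the form $1+O_{k}(\ell^{-2})$. It is therefore bounded below independently of $w$. Taking $w$ large in (\ref{compare}) gives $\liminf_{N}T_{N}(\Lambda')>0$. Each prime solution has weight $O((\log N)^{k+2})$, and the result follows.
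\end{proof}

\end{document}
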